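# On the rational points of split curves of type $E$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The simple singularities $E_6$, $E_7$, $E_8$ deform into families of non-hyperelliptic curves of genus 3 and 4. We study the members over $\mathbb Q$ whose Jacobians have full rational 2-torsion; these are parameterized by the split Cartan subalgebra. We prove that 100% of them have no rational points other than the marked points at infinity. In type $E_7$ the family dominates the moduli space of curves of genus 3.

**Contents**

1. Introduction
2. The split family and its double covers
3. Prym varieties along root lines
4. Counting divisors
5. Applications to 2-Selmer sets

## 1 Introduction

**Background.** The versal deformations of the plane curve singularities $E_6$, $E_7$, $E_8$ are

$$y^3=x^4+y(c_2x^2+c_5x+c_8)+c_6x^2+c_9x+c_{12},$$

$$y^3=x^3y+c_{10}x^2+x(c_2y^2+c_8y+c_{14})+c_6y^2+c_{12}y+c_{18},$$

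$$y^3=x^5+y(c_2x^3+c_8x^2+c_{14}x+c_{20})+c_{12}x^3+c_{18}x^2+c_{24}x+c_{30}.$$

Their smooth members have genus $g=3,3,4$. The projective completion has one point $\infty$ at infinity in types $E_6$ and $E_8$. In type $E_7$ it has two, a flex $\infty$ and a second point $\infty'$. One expects that almost all of these curves over $\mathbb Q$ have no further rational points.

Thorne [Tho15] and Romano and Thorne [RT18] bounded the average size of the 2-Selmer sets of these curves. They deduced that a positive proportion are locally soluble in integers and yet have no integral point. Laga [Lag22, Lag24] bounded the average size of the 2-Selmer groups of the Jacobians, and proved in type $E_6$ that a positive proportion of the curves have only one rational point. This uses the method of Poonen and Stoll [PS14], who showed that the corresponding proportion of odd hyperelliptic curves tends to 1 with the genus.

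In fixed genus these methods stop short of 100%, for two reasons. The local conditions do not eliminate almost all non-zero Selmer classes. Moreover, the zero class is never eliminated, and the Chabauty argument that treats it is only known to succeed for a proportion of curves less than 1.

**The results of this paper.** We remove both obstacles for the curves whose Jacobians have rational 2-torsion.

Fix one of the three types. Let $\Phi$ be the root system, $r$ its rank, $W$ the Weyl group, and $\mathfrak t$ the split Cartan subalgebra over $\mathbb Q$. The space $B$ of coefficients $(c_i)$ is $\mathfrak t/W$ [Tho13]. For $t\in\mathfrak t$ we write $X_t$ for the affine curve, $Y_t$ for its completion, and $J_t$ for the Jacobian. The curve is smooth exactly when no root vanishes at $t$. Put

$$\mathcal T(H)=\{t\in\mathfrak t(\mathbb Q)\mid \alpha(t)\in\mathbb Z\text{ and }0<|\alpha(t)|\le H\text{ for all }\alpha\in\Phi\}.$$

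Then $\#\mathcal T(H)\asymp H^r$. Our main result is the following.

**Theorem 1.1.** *In each of the types $E_6$, $E_7$, $E_8$,*
$$\#\{t\in\mathcal T(H)\mid X_t(\mathbb Q)\neq\emptyset\}\ll H^r(\log H)^{-1/3}.$$
*Thus for 100% of $t$ we have $Y_t(\mathbb Q)=\{\infty\}$ in types $E_6$ and $E_8$, and $Y_t(\mathbb Q)=\{\infty,\infty'\}$ in type $E_7$.*

Up to isomorphism, the curves $Y_t$ are all the smooth members over $\mathbb Q$ with full rational 2-torsion (see §2.1). In type $E_7$ they are the plane quartics with an ordinary rational flex and 28 rational bitangents. Over $\mathbb C$, a general curve of genus 3 occurs in this family. We know of no earlier theorem that determines the rational points on 100% of the members of an everywhere locally soluble family dominating $\mathcal M_3$.

The split curves have density zero when the full families are ordered by the size of the $c_i$. The 100% conjecture for the full families remains open: both halves of our proof use the splitting. These halves are as follows.

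**Theorem 1.2.** *The 2-Selmer set $\operatorname{Sel}_2(Y_t)$ equals $\{0\}$ for all but $O(H^r(\log H)^{-1/3})$ elements $t\in\mathcal T(H)$.*

**Theorem 1.3.** *For every $\epsilon>0$, there are $O_\epsilon(H^{r-1/2+\epsilon})$ elements $t\in\mathcal T(H)$ for which some $P\in X_t(\mathbb Q)$ satisfies $[P-\infty]\in2J_t(\mathbb Q)$.*

**Methodology.** At a prime dividing a root value $\alpha(t)$ exactly once, the Néron model of $J_t$ has two components. The curve then fills only about half of $J_t(\mathbb Q_p)/2J_t(\mathbb Q_p)$. Component groups are used in this way at finitely many chosen primes in [Tho15, RT18]. In the split family the number of useful primes tends to infinity. (Bruin and Lewis [BL20] found experimentally that 2-cover descent is very effective on quartics with rational bitangents.)

To prove Theorem 1.2 we express Selmer classes through divisors of the numbers $\alpha(t)$ and expand the local conditions in Legendre symbols, following Heath-Brown [HB93]. The difficulty is to control the large divisors of up to 120 linear forms in 8 variables at once. We use Gowers norms, as in Matthiesen's work on the divisor function [Mat12]. The bounds of Leng [Len23] and of Leng, Sah and Sawhney [LSS24] allow us to work in progressions of large modulus.

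For Theorem 1.3 we use the double cover of $Y_t$ attached to a root $\alpha$. The key observation is that its Prym variety does not change when $t$ moves in the direction $\alpha^\vee$. (Positive-dimensional fibres of the Prym map in low genus are classical; see [Ver87].) Rational points on different curves can therefore be compared inside one Mordell–Weil group. The uniform Mordell–Lang theorem [GGK21] then shows that the parameters with a point have few repeated differences. The use of Mordell–Lang to exclude additive patterns goes back to Garcia-Fritz and Pasten [GP21]; see also [HMS26, Cho26].

**Notation.** Let $\Phi^+$ be a set of positive roots, $k=\#\Phi^+$, and $\Delta=\prod_{\alpha\in\Phi^+}\alpha$. We normalize $(\alpha,\alpha)=2$ and write $s_\alpha$ for the reflection in $\alpha$. The simple roots are integral coordinates on $\mathfrak t$, and $\mathfrak t^{\rm rs}=\{\Delta\ne0\}$. A thin subset of $\mathfrak t(\mathbb Q)$ contains $O(H^{r-1/2}\log H)$ elements of $\mathcal T(H)$ [Ser97, §13.1]. Implied constants may depend on the family.

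## 2 The split family and its double covers

### 2.1 Singular fibres and 2-torsion

Let $X\subset Y$ be the total spaces of the affine and projective families over $\mathfrak t$. Let $\Lambda$ be the root lattice and put $M=\Lambda/(\Lambda\cap2\Lambda^\vee)$. This is an $\mathbb F_2$-vector space of dimension $2g$, on which $(\ ,\ )$ induces a symplectic form $\langle\ ,\ \rangle$. The images $\bar\alpha$ of the positive roots are distinct and non-zero, and they span $M$.

The following facts are in [Tho13, Theorem 3.8, Corollary 3.16, Lemma 4.9, Corollaries 2.12 and 4.12], which builds on [Slo80]. See also [Lag24, §3].

**Theorem 2.1.**

1. *The morphism $Y\to\mathfrak t$ is flat, projective, and smooth along the marked sections. Its smooth fibres are not hyperelliptic.*
2. *For $t\in\mathfrak t(\mathbb C)$, the singular points of $Y_t$ correspond to the irreducible components of $\Phi_t=\{\alpha\mid\alpha(t)=0\}$. Each is a simple singularity of the corresponding type, and the family over $B$ deforms them versally and independently.*
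3. *Over $\mathfrak t^{\rm rs}$, the group scheme $J[2]$ with its Weil pairing is $W$-equivariantly isomorphic to the constant group $M$.*

The kernel of $W\to\operatorname{Aut}M$ is trivial in type $E_6$ and is $\{\pm1\}$ otherwise. So a member over $\mathbb Q$ with rational 2-torsion comes from a point $\sqrt d\,t$ with $t$ rational, where $d=1$ in type $E_6$. In the other two types $x$, $y$ and the $c_i$ all have even weight, so scaling identifies this curve with $Y_t$ over $\mathbb Q$.

Near $t$, the map $\mathfrak t\to B$ is the quotient by $W(\Phi_t)$. Hence near a singular point of a fibre, $Y$ is analytically a smooth germ times the versal deformation pulled back to its Weyl cover. For components of type $A_1=\{\pm\alpha\}$ and $A_2$, the local equations are respectively

$$uv=\alpha^2,\qquad v^2=u_1u_2u_3. \tag{2.1}$$

These are quotient singularities, by $\mathbb Z/2$ and $(\mathbb Z/2)^2$.

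Define open subsets $\mathfrak t_\alpha^\circ\subset\mathfrak t_\alpha'$ of the hyperplane $\ker\alpha$ as follows. On $\mathfrak t_\alpha^\circ$, no root other than $\pm\alpha$ vanishes. On $\mathfrak t'_\alpha$, no root $\gamma$ with $(\gamma,\alpha)=\pm1$ vanishes. Over $\mathfrak t_\alpha'$, the nodes corresponding to $\{\pm\alpha\}$ form a section $\nu_\alpha:\mathfrak t_\alpha'\to Y$.

The vanishing cycle of this node has class $\bar\alpha\in M$. Indeed, its Picard–Lefschetz transvection for the family over $B$ must act on $M$ as $s_\alpha$. In particular the fibres over $\mathfrak t_\alpha^\circ$ are geometrically irreducible.

### 2.2 Sections

**Proposition 2.2.** *The generic fibre of $X\to\mathfrak t$ has no point over $\mathbb C(\mathfrak t)$.*

*Proof.* Let $\sigma$ be such a point, and let $D\subset X_{\mathbb C}$ be its closure. The variety $X_{\mathbb C}$ is a normal hypersurface. Outside a subset of codimension at least 4, its singularities are those of (2.1), whose class groups are killed by 2. So $2D$ is Cartier outside codimension 4.

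Complete intersection local rings of dimension at least 4 are parafactorial [SGA2, XI, 3.13], so $2D$ is Cartier everywhere. The coordinate ring of $X_{\mathbb C}$ is normal and positively graded, so $2D$ is principal. Thus $2\sigma$ is linearly equivalent to a divisor at infinity. In types $E_6$ and $E_8$ this gives $2\sigma\sim2\infty$, which is impossible on a non-hyperelliptic curve.

In type $E_7$ we have $2\sigma\sim(2-n)\infty+n\infty'$ for some integer $n$. Specialize, over a discrete valuation ring, to a fibre with $\Phi_t$ of type $E_6$. This fibre is an integral rational quartic with one unibranch triple point. The limit of $2\sigma$ is an effective Cartier divisor of degree 2 supported at one point, and that point must therefore be smooth.

Choose a coordinate $\lambda$ on the normalization taking the values $0,\infty,-1$ at the triple point, $\infty$ and $\infty'$. The linear equivalence says that $(1+c\lambda)^2(1+\lambda)^{-n}$, for some $c\in\mathbb C$, lies in the local ring of the triple point. Hence $(1+\lambda)^n\equiv(1+c\lambda)^2\pmod{\lambda^3}$. This forces $n=0$ or $n=2$, so $2\sigma\sim2\infty$ or $2\sigma\sim2\infty'$. Both are impossible as before. ∎

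### 2.3 Local conditions

For a field $F\supset\mathbb Q$ and $t\in\mathfrak t^{\rm rs}(F)$, let
$$\delta:Y_t(F)\to H^1(F,J_t[2])=F^\times/F^{\times2}\otimes M$$
send $P$ to the Kummer class of $[P-\infty]$. The set $\operatorname{Sel}_2(Y_t)$ consists of the classes over $\mathbb Q$ that lie in $\delta(Y_t(\mathbb Q_v))$ for every place $v$.

Pairing a class $\xi$ with $\eta\in M$ gives a square class $\xi_\eta$. Over $\mathbb Q_p$, the class $\xi$ also has a valuation $v_p(\xi)\in M$.

**Proposition 2.3.** *There are an even integer $N_0$ and polynomials $\psi_{\alpha,\eta}$ on $\mathfrak t$, for $\alpha\in\Phi^+$ and $\eta\in\bar\alpha^\perp$, with the following properties. Each $\psi_{\alpha,\eta}$ is a unit of $\mathbb Z[1/N_0]$ times a product of roots $\gamma$ with $(\gamma,\alpha)=\pm1$. If $t\in\mathcal T(H)$, $p\nmid N_0$ and $\xi\in\delta(Y_t(\mathbb Q_p))$, then:*

1. *If $p\nmid\Delta(t)$, then $v_p(\xi)=0$.*
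2. *If $p\mid\alpha(t)$ and $p^2\nmid\Delta(t)$, then one of the following holds:*
   - **(U)** $v_p(\xi)=0$ *and* $\xi_{\bar\alpha}=1$;
   - **(R)** $v_p(\xi)=\bar\alpha$ *and* $\xi_\eta=\psi_{\alpha,\eta}(t)$ *for all* $\eta\in\bar\alpha^\perp$.

*Proof.* Pull back $[2]:J\to J$ along $P\mapsto[P-\infty]$, and push out by $\langle\,\cdot\,,\eta\rangle$. This gives an étale double cover $Y^\eta$ of $Y$ over $\mathfrak t^{\rm rs}$. It is split along $\infty$, and its fibre at $P$ has class $\delta(P)_\eta$. Extend it to $Y$ by normalization. We make three observations.

First, $Y^\eta$ is étale over the smooth locus of $Y\to\mathfrak t$. The divisor above $\ker\alpha$ is irreducible and meets the section $\infty$ transversally. The cover is split along that section, so it is unramified along the divisor. Purity of the branch locus gives the claim.

Second, $Y^{\bar\alpha}$ is split over the smooth locus above $\mathfrak t_\alpha^\circ$. A loop in the smooth part of a nodal fibre moves to a loop disjoint from the vanishing cycle. So the cover is geometrically trivial on these fibres, and it is split along $\infty$.

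Third, if $\eta\in\bar\alpha^\perp$, then $Y^\eta$ is étale along $\nu_\alpha$. Indeed, the local fundamental group of the smooth locus of $uv=\alpha^2$ is generated by the vanishing cycle. So $\nu_\alpha^*Y^\eta$ is given by the square root of a unit on $\mathfrak t_\alpha'$. This defines $\psi_{\alpha,\eta}$.

Choose $N_0$ so that these statements, the description of the singular points over $\mathfrak t^{\rm rs}$ and $\mathfrak t_\alpha^\circ$, and the étale local form $uv=\alpha^2$ all hold over $\mathbb Z[1/N_0]$. Let $\xi=\delta(P)$. If $P$ reduces to a smooth point, the first two observations give part 1 and (U).

If $P$ reduces to the node, the third observation gives the equations in (R). In particular $v_p(\xi)\in\{0,\bar\alpha\}$. The node has thickness 2, so the Néron component group is $\mathbb Z/2$. The point $P$ meets the exceptional component of the regular model, and so $[P-\infty]$ has non-zero image in this group. It is therefore not divisible by 2 over the maximal unramified extension of $\mathbb Q_p$. Hence $v_p(\xi)\ne0$. ∎

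### 2.4 Two lemmas on roots

For a root $\alpha$, there are $20$, $32$ or $56$ roots $\gamma$ with $(\gamma,\alpha)=1$. The roots orthogonal to $\alpha$ form a system of type $A_5$, $D_6$ or $E_7$, whose Weyl group permutes these $\gamma$ transitively.

**Lemma 2.4.** *Let $I\subset\Phi^+$ be non-empty. Then either $I$ contains two orthogonal roots, or there is $\alpha\in\Phi^+\setminus I$ such that $s_\alpha$ does not preserve $\pm I$.*

*Proof.* Suppose neither holds. Take $\alpha\in I$ and $\gamma$ with $(\gamma,\alpha)=1$. Then $\pm I$ contains $\gamma$ or $s_\gamma\alpha=\alpha-\gamma$, and both have inner product 1 with $\alpha$. The roots orthogonal to $\alpha$ lie outside $\pm I$, so their reflections preserve $\pm I$. By transitivity, $\pm I$ contains every root having inner product 1 with $\alpha$. Two of these are orthogonal, as one sees in a subsystem $A_3$. This is a contradiction. ∎

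For $S\subset\Phi^+$, let $M_S\subset M$ be the span of its image. For $\alpha\in\Phi^+$ put

$$u_\alpha=\frac{\#(\{0,\bar\alpha\}\cap M_S^\perp)}2,\qquad r_\alpha=\frac{\#(\bar\alpha^\perp\cap M_S^\perp)}{\#\bar\alpha^\perp}=\frac2{\#(M_S+\mathbb F_2\bar\alpha)}.$$

Put $\theta_\alpha=u_\alpha+r_\alpha$ if $\alpha\in S$, and $\theta_\alpha=\max(u_\alpha,r_\alpha)$ otherwise.

**Lemma 2.5.** *If $S\neq\emptyset$, then $\sum_{\alpha\in\Phi^+}(\theta_\alpha-1)\le-3$.*

*Proof.* Let $\Phi_1$ be the set of positive roots whose image is not in $M_S^\perp$. It has at least 20 elements. On $\Phi_1$ we have $u_\alpha=1/2$ and $r_\alpha\le1/2$. Outside $S$ we always have $\theta_\alpha\le1$.

If $\dim M_S\le2$, then $\#S\le3$, and the sum is at most $3-17/2$.

If $\dim M_S\ge3$, then $r_\alpha\le1/4$ for every $\alpha$. So $\theta_\alpha\le3/4$ on $\Phi_1$, and $\theta_\alpha\le5/4$ on $S\setminus\Phi_1$. The latter set consists of pairwise orthogonal roots, so it has at most 8 elements. The sum is at most $2-5$. ∎

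## 3 Prym varieties along root lines

In this section we prove Theorem 1.3. Fix a root $\alpha$ and let $\widetilde Y=Y^{\bar\alpha}$ over $\mathfrak t^{\rm rs}$. Let $\iota$ be the covering involution and $\widetilde\infty$ a section above $\infty$.

Let $A\to\mathfrak t^{\rm rs}$ be the Prym scheme. It is principally polarized of relative dimension $g-1\ge2$, and $A[2]\cong\bar\alpha^\perp/\bar\alpha$ is constant [Mum74]. It extends to an abelian scheme wherever $\Delta$ and a fixed integer are invertible. A 2-descent therefore gives

$$\operatorname{rank}A_t(\mathbb Q)\ll1+\#\{p:p\mid\Delta(t)\}\ll\frac{\log H}{\log\log H}\qquad(t\in\mathcal T(H)). \tag{3.1}$$

The Abel–Prym map $j:\widetilde Y\to A$, $Q\mapsto(1-\iota)[Q-\widetilde\infty]$, is injective. Indeed, $j(Q)=j(Q')$ means $Q+\iota Q'\sim Q'+\iota Q$. This forces $Q=Q'$, because $\widetilde Y_t$ is not hyperelliptic and $\iota$ has no fixed point.

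### 3.1 Monodromy

**Proposition 3.1.** *Over $U=\{(t,s)\in\mathfrak t\times\mathbb A^1\mid t,\ t+s\alpha^\vee\in\mathfrak t^{\rm rs}\}$ there is a unique isomorphism of abelian schemes $A_{t+s\alpha^\vee}\cong A_t$ that is the identity at $s=0$. It is defined over $\mathbb Q$.*

*Proof.* Take $t$ to be the generic point, and embed $\mathbb Q(\mathfrak t)$ in $\mathbb C$. The line $t+s\alpha^\vee$ meets $\ker\gamma$ only if $(\gamma,\alpha)\ne0$, and it then does so transversally at a point of $\mathfrak t_\gamma^\circ$. By (2.1), the monodromy there is the square of the Dehn twist about a curve $v$ of class $\bar\gamma$.

If $(\gamma,\alpha)=\pm1$, the preimage of $v$ in $\widetilde Y$ is connected. The monodromy lifts to the twist about this preimage, whose homology class is $\iota$-invariant.

If $\gamma=\pm\alpha$, the preimage consists of two curves. The cover is trivial on the complement of $v$, so the two curves together bound a subsurface and are homologous. Their common class is again $\iota$-invariant.

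Invariant and anti-invariant classes are orthogonal. So in both cases the monodromy is trivial on $H_1(A,\mathbb Q)=H_1(\widetilde Y,\mathbb Q)^-$. These loops generate the fundamental group of the punctured affine line. The period map therefore lifts to the Siegel space, a bounded domain, and is constant. Thus $A$ is constant along the line.

The isomorphism normalized at $s=0$ is unique by rigidity, so it descends to $\mathbb Q(\mathfrak t)$. It extends over $U$ because $U$ is normal. ∎

**Proposition 3.2.** *For $t\in\mathfrak t^{\rm rs}(\mathbb Q)$ outside a thin set, $A_t$ is geometrically simple.*

*Proof.* Let $\beta$ be a root orthogonal to $\alpha$. Transport a vanishing cycle $v_\beta$ to a fixed base point of $\mathfrak t^{\rm rs}(\mathbb C)$. It has two lifts, $v'_\beta$ and $\iota v'_\beta$. Put $w_\beta=v'_\beta-\iota v'_\beta$. The monodromy on $H_1(\widetilde Y)^-$ is $c\mapsto c\pm(c\cdot w_\beta)w_\beta$. Moreover
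$$\tfrac12\,w_\beta\cdot w_{\gamma}=v'_\beta\cdot v'_{\gamma}-v'_\beta\cdot\iota v'_{\gamma}\equiv v_\beta\cdot v_{\gamma}\equiv(\beta,\gamma)\pmod2 .$$

The Cartan matrices of $A_5,D_6,E_7$ have ranks $4,4,6$ modulo 2, which is $2\dim A$ in each case. So the $w_\beta$ span $H_1(A,\mathbb Q_2)$. A non-zero subspace stable under a finite index subgroup of the monodromy group must then contain some $w_\beta$. It contains all of them, since these root systems are irreducible.

Outside a thin set, the image of Galois on the 2-adic Tate module of $A_t$ equals the image of the arithmetic fundamental group of $\mathfrak t^{\rm rs}$ [Ser97, §10.6]. Every open subgroup then acts irreducibly, and $A_t$ is geometrically simple. ∎

### 3.2 Repeated differences

Call $t\in\mathfrak t^{\rm rs}(\mathbb Q)$ *general* if $A_t$ is geometrically simple and the line $t+s\alpha^\vee$ meets $\mathfrak t_\alpha^\circ$. The remaining $t$ form a thin set.

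Using Proposition 3.1, let $C_{t,s}\subset A_t$ be the image of $\widetilde Y_{t+s\alpha^\vee}$ under $j$. Call a point of $A_t$ a *base point* if it lies on every $C_{t,s}$. By the uniqueness in Proposition 3.1, this notion depends only on the line.

**Lemma 3.3.** *The set of $t$ for which some $Q\in\widetilde Y_t(\mathbb Q)$ above $X_t$ maps to a base point is thin.*

*Proof.* The points $Q$ mapping to base points form a closed subset of $\widetilde Y$. It is a proper subset, since the curves along a general line degenerate and so are not all isomorphic. Its image in $X$ has dimension at most $r$. By Proposition 2.2, no component of this image maps birationally to $\mathfrak t$. ∎

We use the following theorem of Gao, Ge and Kühne [GGK21, Theorem 1.1].

**Theorem 3.4.** *Let $V$ be an irreducible closed subvariety of a polarized complex abelian variety $A'$, and let $\Gamma\subset A'(\mathbb C)$ be a subgroup of finite rank. Then $V\cap\Gamma$ is covered by at most $c^{1+\operatorname{rank}\Gamma}$ cosets of abelian subvarieties contained in $V$. The constant $c$ depends only on $\dim A'$ and $\deg V$.*

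**Proposition 3.5.** *Let $t$ be general. Let $\mathcal S_t$ be the set of $s\in\mathbb Q$ such that $C_{t,s}$ contains a rational point that is not a base point. Then for every $h\neq0$,*
$$\#\{s\in\mathcal S_t\mid s+h\in\mathcal S_t\}\le c^{1+\operatorname{rank}A_t(\mathbb Q)},$$
*with $c$ independent of $t$ and $h$.*

*Proof.* We omit $t$ from the notation. Let $\Sigma\subset A^2\times\mathbb P^1$ be the closure of
$$\{(a,a',s)\mid a\in C_s,\ a'\in C_{s+h}\}.$$
It is an irreducible threefold, and each of its fibres over $\mathbb P^1$ lies in a product of two curves. Let $V$ be its image in $A^2$. The construction is algebraic in $(t,h)$. By noetherian induction, $\deg V$ is bounded, and so is the number of $s$ for which $C_s$ contains a given non-base point.

We claim that every coset $G\subset V$ of positive dimension is $\{a\}\times A$ or $A\times\{a\}$ for a base point $a$. The proposition then follows from Theorem 3.4 with $\Gamma=A(\mathbb Q)^2$.

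Since $A$ is simple, each projection $G\to A$ is surjective or constant, and at least one is surjective. Choose an irreducible closed subset $G'\subset\Sigma$ mapping onto $G$. As $G$ does not lie in a product of two curves, $G'$ dominates $\mathbb P^1$. If a projection has constant value $a$, then $a$ lies on infinitely many $C_s$ and is a base point.

Suppose both projections are surjective. The curves $C_s$ sweep out at most a surface, so $\dim A=2$. The dimension of $G$ is even and at most 3, so both projections are finite étale. The geometric generic fibre of $G'\to\mathbb P^1$ contains an irreducible curve in $G$. This curve is a component of the preimage of $C_s$, and also of the preimage of $C_{s+h}$. Its normalization is thus a common finite étale cover of $Y_{t+s\alpha^\vee}$ and $Y_{t+(s+h)\alpha^\vee}$ over $\overline{\mathbb C(s)}$.

In residue characteristic zero, potentially good reduction passes in both directions along finite étale covers of curves of genus at least 2. One direction is the specialization theorem for $\pi_1$, and the other is [LL99, Corollary 4.10]. Consider the set of places $s_0\in\mathbb C$ where $Y_{t+s\alpha^\vee}$ fails to have potentially good reduction. It is therefore invariant under translation by $h$. But it is finite, and it is non-empty because the line meets $\mathfrak t_\alpha^\circ$. This contradiction proves the claim. ∎

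*Proof of Theorem 1.3.* If $[P-\infty]\in2J_t(\mathbb Q)$, then $P$ lifts to a point $Q\in\widetilde Y_t(\mathbb Q)$. After discarding a thin set, we may assume that $t$ is general and that $j(Q)$ is not a base point.

The set $\mathcal T(H)$ meets $O(H^{r-1})$ cosets of $\mathbb Z\alpha^\vee$. Suppose one coset contains $n\geq1$ of the remaining parameters, and fix one of them, $t$. We obtain $n$ integers of $\mathcal S_t$ in $[-H,H]$. Summing Proposition 3.5 over $0<|h|\le2H$ and using (3.1) gives $n(n-1)\ll_\epsilon H^{1+\epsilon}$. The theorem follows. ∎

## 4 Counting divisors

From now on $H$ is large, and
$$L=\log\log H,\qquad z_0=\exp(L^2),\qquad z_1=H^{1/L^3}.$$
A positive integer is *rough* if all its prime factors exceed $z_1$. Let $\mathcal D$ be the set of rough squarefree integers $d\le H^{1/2}$, including $d=1$. Mertens' theorem gives $\sum_{d\in\mathcal D}1/d\ll L^3$.

The next theorem says that the conditions $d_\gamma\mid\gamma(t)$ are independent on average, although $\prod d_\gamma$ may be far larger than $\#\mathcal T(H)$.

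**Theorem 4.1.** *Let $q\le H^{1/10}$ have no prime factor above $z_1$, and let $\mathcal C$ be the intersection of $\mathcal T(H)$ with a residue class modulo $q$. For $\gamma\in\Phi^+$, let $f_\gamma:\mathcal D\to\mathbb C$ be bounded by 1. Then, uniformly in these data,*
$$\sum_{t\in\mathcal C}\ \prod_{\gamma\in\Phi^+}\ \sum_{\substack{d\in\mathcal D\\ d\mid\gamma(t)}}f_\gamma(d)=\#\mathcal C\cdot\Big(\prod_{\gamma\in\Phi^+}\sum_{d\in\mathcal D}\frac{f_\gamma(d)}d+O(e^{-L^2})\Big).$$

We use the terminology of [Len23] for nilsequences $F(g(n)\Gamma)$, always of degree at most $k$. The letter $K$ denotes a quantity between 1 and $\exp(L^{O(1)})$ that may change at each occurrence. The exponents in a conclusion depend only on those in the hypotheses. Call a nilsequence *moderate* if its dimension is $L^{O(1)}$ and its complexity and Lipschitz norm are at most $K$.

The following are cases of the inverse theorem of [LSS24, Theorem 1.2] and of the main theorem of [Len23].

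**Theorem 4.2.** *Let $N\ge H^{1/10}$.*

1. *If $f:[N]\to\mathbb C$ satisfies $|f|\le K$ and $\|f\|_{U^k[N]}\ge1/K$, then $|\mathbb E_{n\in[N]}f(n)\phi(n)|\ge1/K$ for some moderate nilsequence $\phi$.*
2. *Let $F(g(n)\Gamma)$ be moderate, with $G$ nilpotent of step $s$. Suppose that $F$ has non-zero frequency $\zeta$, with $|\zeta|\le K$, along the last term $G_{(s)}$ of the lower central series. If $|\mathbb E_{n\in[N]}F(g(n)\Gamma)|\ge1/K$, then there are at most $\dim G$ horizontal characters $\chi_i$, of size at most $K$, such that $\|\chi_i\circ g\|_{C^\infty[N]}\le K$ and $\zeta$ vanishes on $G'_{(s)}$, where $G'=\bigcap\ker\chi_i$.*

We also use the standard operations on nilsequences: expansion into vertical characters, factorization along horizontal characters, and passage to rational subgroups and quotients. Each costs a factor $K$ [Len23, Appendices A and B].

**Lemma 4.3.** *Let $\phi$ be a moderate nilsequence, $N\ge H^{9/10}/K$, $z_1\le D\le H^{1/2}$ and $\epsilon\ge1/K$. Then at most $\epsilon D$ rough integers $d\in[D,2D]$ admit a residue $c$ with*
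$$\big|\mathbb E_{n\in[N],\,n\equiv c\ (d)}\,\phi(n)-\mathbb E_{n\in[N]}\,\phi(n)\big|\ge\epsilon.$$

*Proof.* Write $\phi(n)=F(g(n)\Gamma)$. We use induction on the step $s$ of $G$; the case of the trivial group is clear. Suppose that more than $\epsilon D$ values of $d$ are exceptional. Approximate $F$ uniformly by a sum of $K$ vertical characters. After decreasing $\epsilon$ by a factor $K$, we may assume that $F$ has a single frequency $\zeta$. If $\zeta=0$, we pass to $G/G_{(s)}$ and apply the induction hypothesis. So suppose $\zeta\neq0$.

We first obtain characters $\chi_i$ as in Theorem 4.2(2). This is immediate if $|\mathbb E_{[N]}\phi|\ge\epsilon/2$. Otherwise we apply that theorem to $m\mapsto g(c+dm)$ for each exceptional $d$, taking $|c|\le d$. There are only $K$ possible tuples $(\chi_i)$, so one tuple works for $D/K$ values of $d$.

Write $\chi_i(g(n))=\sum_ja_jn^j$. We show by descending induction on $j\geq1$ that $\|Qa_j\|_{\mathbb R/\mathbb Z}\le K/N^j$ for some positive integer $Q\le K$. The coefficient of $m^j$ in $\chi_i(g(c+dm))$ is
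$$d^j\sum_{l\ge j}\binom lj a_lc^{\,l-j}.$$
Use the cases $l>j$ and the bound $|c|\le N$. They give $Q'\le K$ such that $\|Q'a_jd^j\|_{\mathbb R/\mathbb Z}\le K(D/N)^j$ for $D/K$ integers $d\le2D$. Vinogradov's lemma for polynomials [GT12, Lemma 4.5] now gives the case $j$. Replacing the $\chi_i$ by multiples, which does not change $G'$, we get $\|\chi_i\circ g\|_{C^\infty[N]}\le K$.

We can therefore factor $g=g_{\rm sm}\,g'\,g_{\rm rat}$, where $g_{\rm sm}$ is $(K,N)$-smooth, $g_{\rm rat}$ is $K$-rational, and $g'$ takes values in the normal subgroup $G'$. Divide $[N]$ into progressions $P$, of length at least $N/K$ and difference at most $K$, on which $g_{\rm rat}\Gamma$ is constant and $g_{\rm sm}$ is nearly constant. On each $P$, the sequence $\phi$ is within $\epsilon/10$ of a moderate nilsequence on $G'$. This nilsequence is invariant under $G'_{(s)}$, so it has step less than $s$.

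Since $K<z_1$, the difference of $P$ is coprime to every rough $d$. So each class modulo $d$ meets $P$ in $\#P/d+O(1)$ points, which form a class modulo $d$ in the parameter of $P$. Apply the induction hypothesis to every $P$, with $\epsilon$ divided by a sufficiently large $K$, and average over $P$. Fewer than $\epsilon D$ values of $d$ are then exceptional, a contradiction. ∎

*Proof of Theorem 4.1.* Write $t=t_0+qt'$, where $t_0$ has coordinates in $[0,q)$, and put $N=H/q$. Then $\#\mathcal C\asymp N^r$. For $0<|\gamma(t_0)+qn|\le H$ define
$$F_\gamma(n)=\sum_{d\in\mathcal D}f_\gamma(d)\big(1_{d\mid\gamma(t_0)+qn}-1/d\big),$$
and put $F_\gamma(n)=0$ otherwise. A non-zero integer of size at most $H$ has at most $L^3$ rough prime factors, so $|F_\gamma|\le2^{L^3+1}$.

The term $d=1$ vanishes. For the other terms $(d,q)=1$, so the divisibility condition is one residue class of $n$ modulo $d$. Apply Lemma 4.3 to each dyadic range of $d$. For every moderate $\phi$ and every $\epsilon\ge1/K$ we get
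$$\Big|\sum_nF_\gamma(n)\phi(n)\Big|\ll(1+\|\phi\|_\infty)(\epsilon N\log H+H^{1/2}).$$
Here $\epsilon$ may be chosen after the bounds on $\phi$. So Theorem 4.2(1) implies $\|F_\gamma\|_{U^k}\le e^{-L^4}$.

The $k$ positive roots are pairwise non-proportional. We apply the generalized von Neumann inequality [GW10, Theorem 2.3] in $\mathbb Z/N'$, for a prime $N'\asymp N$ large enough to prevent wrapping. It allows us to replace the $k$ divisor sums, one at a time, by the constants $\sum_d f_\gamma(d)/d$. The total error is $O(N^r2^{kL^3}e^{-L^4})$, which suffices. ∎

## 5 Applications to 2-Selmer sets

### 5.1 The shape of a Selmer class

Call $t\in\mathcal T(H)$ *typical* if $\Delta(t)$ has at most $L^2$ distinct prime factors and is not divisible by $p^2$ for any prime $p>z_0$. The proportion of $t$ with $p^2\mid\Delta(t)$ is $O(p^{-2})$. By Hölder's inequality, the number of divisors of $\Delta(t)$ has mean $e^{O(L)}$. So all but a proportion $O(e^{-L^2/2})$ of the parameters are typical.

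Let $\mathcal P$ be the set of primes in $(z_0,z_1]$, and put $\lambda=\sum_{p\in\mathcal P}1/p=L+O(\log L)$. For squarefree $n$, let $\rho(n)$ be the proportion of classes $t$ modulo $n$ with $n\mid\Delta(t)$. Then $\rho(p)=k/p+O(p^{-2})$.

Let $t$ be typical and $\xi\in\operatorname{Sel}_2(Y_t)$. By Proposition 2.3, the part of $\xi$ supported on primes above $z_0$ is $\sum_\gamma m_\gamma\otimes\bar\gamma$, with $m_\gamma\mid\gamma(t)$. Let $I$ be the set of $\gamma$ for which the rough part of $m_\gamma$ exceeds $H^{1/2}$. For $\gamma\in I$, replace $m_\gamma$ by $\gamma(t)\cdot(\gamma(t)/m_\gamma)$, which is the same square class. This gives

$$\xi=\xi_0+\sum_{\gamma\in I}\gamma(t)\otimes\bar\gamma+\sum_{\gamma\in\Phi^+}d_\gamma e_\gamma\otimes\bar\gamma. \tag{5.1}$$

Here $d_\gamma\in\mathcal D$, the integer $e_\gamma$ is a product of primes in $\mathcal P$, and $d_\gamma e_\gamma\mid\gamma(t)$. The class $\xi_0$ involves only $-1$ and primes $p\le z_0$ dividing $N_0\Delta(t)$.

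Put $S=\{\gamma\mid d_\gamma e_\gamma\ne1\}$, and call $(\xi_0,I,S)$ the *shape* of $\xi$. If $\xi\ne0$, its shape is not $(0,\emptyset,\emptyset)$. Let $a=a(\xi_0)$ be the product of the primes $p\nmid N_0$ with $v_p(\xi_0)\ne0$. Then $a\mid\Delta(t)$, and $a$ has at most $L^2$ prime factors. Summing over all possible $\xi_0$ gives

$$\sum_{\xi_0}\rho(a(\xi_0))\ll\prod_{p\le z_0}\big(1+\#M\cdot\rho(p)\big)\ll L^{O(1)}. \tag{5.2}$$

**Proposition 5.1.** *Fix a shape $(\xi_0,I,S)\neq(0,\emptyset,\emptyset)$. The proportion of $t\in\mathcal T(H)$ that are typical and admit a Selmer class of this shape is at most $\rho(a)L^{O(1)}e^{-L/2}$, uniformly in the shape.*

In both cases of the proof we use Brun's pure sieve. Suppose that a proportion $\kappa_p\ll1/p$ of the classes modulo $p$ is excluded for each $p\in\mathcal P$. Inclusion–exclusion, truncated at products of $2\lceil L^2\rceil$ primes, majorizes the indicator function of the surviving set. The majorant has moduli $H^{O(1/L)}$ and mean $\prod(1-\kappa_p)+O(e^{-L^2})$.

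### 5.2 The case $S=\emptyset$

Here $\xi$ is determined by $t$ and the shape. At a prime $p\in\mathcal P$ dividing $\alpha(t)$, condition (R) must hold if $\alpha\in I$, and (U) must hold otherwise. We find a root $\alpha$ for which these conditions exclude many points of $\mathfrak t^\circ_\alpha(\mathbb F_p)$. Note that two roots other than $\pm\alpha$ are proportional on $\ker\alpha$ only if they agree up to sign and $s_\alpha$.

Suppose that $I$ contains orthogonal roots $\alpha$ and $\beta$. Choose $\eta\in\bar\alpha^\perp$ with $\langle\eta,\bar\beta\rangle=1$. Then (R) requires
$$(\xi_0)_\eta\,\psi_{\alpha,\eta}(t)\prod_{\gamma\in I,\ \langle\eta,\bar\gamma\rangle=1}\gamma(t)$$
to be a square modulo $p$. By the description of $\psi_{\alpha,\eta}$, the restriction of this polynomial to $\ker\alpha$ contains the factor $\beta$ exactly once.

Suppose instead that $\alpha\notin I$ and $s_\alpha$ does not preserve $\pm I$. Then (U) requires
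$$(\xi_0)_{\bar\alpha}\prod_{\gamma\in I,\ (\gamma,\alpha)=\pm1}\gamma(t)$$
to be a square modulo $p$. On $\ker\alpha$ this polynomial again has a simple linear factor.

In either situation the Lang–Weil estimate gives $\kappa_p=1/(2p)+O(p^{-3/2})$. By Lemma 2.4, this covers every non-empty $I$.

If $I=\emptyset$, then $\xi_0\ne0$. Choose $\alpha$ such that $(\xi_0)_{\bar\alpha}$ is represented by a squarefree integer $n\neq1$. Then $\log|n|\ll L^4$. Let $\chi$ be the quadratic character of $\mathbb Q(\sqrt n)$. When $\chi(p)=-1$, condition (U) excludes all of $\mathfrak t_\alpha^\circ(\mathbb F_p)$. The elementary upper bound for Dirichlet series near 1 gives
$$\sum_{p\le z_1}\frac{\chi(p)}p=\log\sum_{m\ge1}\frac{\chi(m)}{m^{1+1/\log z_1}}+O(1)\le\log\log(4|n|)+O(1)\le O(\log L).$$

So in all cases $\sum_{p\in\mathcal P}\kappa_p\ge L/2-O(\log L)$. Applying the sieve within the classes where $a\mid\Delta(t)$ proves Proposition 5.1 when $S=\emptyset$.

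### 5.3 The case $S\neq\emptyset$

We bound the number of parameters by summing over all the data in (5.1).

A *configuration* consists of two ordered lists of primes of $\mathcal P$ for each $\gamma\in\Phi^+$. The first has length $n_\gamma$ and lists the prime factors of $e_\gamma$. The second has length $n_\gamma'$ and lists the other primes of $\mathcal P$ dividing $\gamma(t)$. All listed primes are distinct, and there are at most $L^2$ of them. Write $m$ for their product, and give the configuration the weight $\omega=1/\prod n_\gamma!\,n_\gamma'!$.

We also sum over $d_\gamma\in\mathcal D$. For $\gamma\notin S$ we require $n_\gamma=0$ and $d_\gamma=1$. For $\gamma\in S$ we require $d_\gamma>1$ whenever $n_\gamma=0$.

Let $p$ be a prime listed under $\alpha$. Then $t$ must reduce into $\mathfrak t_\alpha^\circ(\mathbb F_p)$. Condition (R) must hold at $p$ if exactly one of "$\alpha\in I$" and "$p\mid e_\alpha$" is true, and (U) must hold otherwise. Put $M_p=\bar\alpha^\perp$ in the first case and $M_p=\{0,\bar\alpha\}$ in the second. Expanding over a basis of $M_p$, the indicator function of the required equations takes the form

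$$\frac1{\#M_p}\sum_{\eta\in M_p}\varepsilon_{p,\eta}(t)\prod_{\gamma\in S,\ \langle\eta,\bar\gamma\rangle=1}\Big(\frac{d_\gamma e_\gamma}p\Big). \tag{5.3}$$

The root $\alpha$ contributes to no $\xi_\eta$ with $\eta\in M_p$. So, the shape and the list containing $p$ being fixed, the sign $\varepsilon_{p,\eta}(t)$ depends only on $p$, $\eta$ and $t$ modulo $p$. Let $\pi_p\in[0,1]$ be the mean of (5.3) over $\mathfrak t^\circ_\alpha(\mathbb F_p)$, and put
$$\Sigma=\sum_{\text{configurations}}\frac\omega m\sum_{(d_\gamma)}\frac1{\prod d_\gamma}\prod_{p\mid m}\pi_p.$$

**Lemma 5.2.** *The proportion in Proposition 5.1 is $\ll\rho(a)(e^{-k\lambda}\Sigma+e^{-L^2/2})$.*

*Proof.* Fix a configuration. No unlisted prime of $\mathcal P$ divides $\Delta(t)$. Majorize this condition by the sieve sum $\sum_b\mu(b)1_{b\mid\Delta(t)}$. For each $b$, split $t$ into classes modulo $q=abm$, which is at most $H^{1/10}$.

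On a fixed class, the product of the expressions (5.3) is an average of functions $\pm\prod_\gamma f_\gamma(d_\gamma)$ with $|f_\gamma|\le1$. Theorem 4.1 therefore lets us replace each condition $d_\gamma\mid\gamma(t)$ by the weight $1/d_\gamma$. Each class contains a proportion $q^{-r}(1+O(q/H))$ of $\mathcal T(H)$. The total error is
$$\ll e^{-L^2}\rho(a)\sum_{\text{configurations}}\frac\omega m\sum_b\rho(b)\ll\rho(a)e^{-L^2+O(L)}.$$

The main term factors by the Chinese remainder theorem. The modulus $a$ contributes $\rho(a)$, and a listed prime contributes at most $\pi_p/p$. The sieve sum contributes $\sum_b\mu(b)\rho(b)\ll e^{-k\lambda}$. ∎

**Lemma 5.3.** *We have $\Sigma\ll L^{O(1)}\exp\big(\lambda\sum_\alpha\theta_\alpha\big)$, with $\theta_\alpha$ as in §2.4.*

*Proof.* Fix the lengths of the lists. For each $\gamma\in S$ choose a distinguished variable: the first prime factor of $e_\gamma$ if $n_\gamma>0$, and $d_\gamma$ otherwise. This variable is odd, squarefree and larger than $z_0$.

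For the at most $k$ distinguished primes, use the bound $\pi_p\le1$. For all other listed primes, expand $\pi_p$ by (5.3). We obtain an average of terms indexed by tuples $(\eta_p)$.

Consider a term in which $\langle\eta_p,\bar\gamma\rangle=1$ for some undistinguished $p$ and some $\gamma\in S$. Let $n$ be the distinguished variable of $\gamma$, and fix all variables except $n$ and $p$. The only factor involving both is $(\frac np)$. We use the bilinear estimate [HB93, Lemma 4]: for coefficients bounded by 1 and supported on odd squarefree integers,
$$\sum_{N_1<n\le2N_1}\ \sum_{N_2<n'\le2N_2}a_nb_{n'}\Big(\frac n{n'}\Big)\ll N_1N_2\min(N_1,N_2)^{-1/32}.$$
The sum over $n$ and $p$, with its weight $1/(np)$, is therefore $O((\log H)^2z_0^{-1/32})$. Summing trivially over the other variables and the lengths, all such terms contribute $z_0^{-1/32}e^{O(L)}=o(1)$.

In the remaining terms every $\eta_p$ lies in $M_S^\perp$, and we estimate trivially. An undistinguished prime listed under $\alpha$ contributes at most $u_\alpha/p$ in case (U), and $r_\alpha/p$ in case (R). Using the same weights for the distinguished primes costs a bounded factor.

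For $\alpha\in S$, one list is of each kind. For $\alpha\notin S$, only one list occurs. So summing over the lists under $\alpha$, with their factorial weights, gives at most $\exp(\lambda\theta_\alpha)$. The sums over the $d_\gamma$ give $L^{O(1)}$. ∎

By Lemmas 2.5 and 5.3 we have $e^{-k\lambda}\Sigma\ll L^{O(1)}e^{-3\lambda}$. Lemma 5.2 now completes the proof of Proposition 5.1. ∎

### 5.4 Proofs of the main theorems

*Proof of Theorem 1.2.* There are $O(1)$ choices of $I$ and $S$. Sum Proposition 5.1 over all shapes using (5.2), and add the atypical parameters. The proportion of $t$ with $\operatorname{Sel}_2(Y_t)\ne\{0\}$ is at most $L^{O(1)}(\log H)^{-1/2}\ll(\log H)^{-1/3}$. ∎

*Proof of Theorem 1.1.* Let $P\in X_t(\mathbb Q)$. If $\delta(P)\neq0$, then $t$ is one of the exceptions in Theorem 1.2. If $\delta(P)=0$, then $[P-\infty]\in2J_t(\mathbb Q)$, and $t$ is counted in Theorem 1.3. ∎
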